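\documentclass[11pt,a4paper]{article}

\usepackage[english]{babel}
\usepackage{times}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}

\title{Classification of critical points of small volume\\ for the liquid drop energy}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We describe the critical points of small volume and bounded isoperimetric ratio for the perimeter plus a Riesz repulsion, in every dimension $n\ge3$. They converge to clusters of equal balls in mechanical equilibrium, and each nondegenerate cluster is the limit of exactly one family of critical points. In particular, below the isoperimetric ratio of four balls there are exactly four shapes: the ball, the double sphere, a chain of three spheres and a ring of three spheres.

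The main step is a structure theorem for boundaries whose mean curvature has small Lipschitz constant: two bubbles are either disjoint or joined by a single catenoidal neck. No assumption is made on symmetry, topology or Morse index.
\end{abstract}

\tableofcontents

\section{Introduction}

We consider the energy
\[
F(E):=P(E)+\iint_{E\times E}\frac{dx\,dy}{|x-y|^\alpha},\qquad E\subset\R^n,
\]
where $P$ is the perimeter and, throughout the paper, $n\ge3$ and $\alpha\in(0,n-1)$. For $n=3$ and $\alpha=1$ this is Gamow's model of the nucleus. Minimizers with small prescribed volume are balls \cite{KM}, and in Gamow's model the minimizers are now known for every volume \cite{CG}. Much less is known about critical points, on which the theory of fission of Bohr and Wheeler \cite{BW} is based.

Dipierro, Novaga and Valdinoci \cite{DNV} proved that, if $P$ is replaced by a fractional perimeter, a critical point whose volume is small compared with its isodiametric ratio is a ball. They observed that their method cannot reach the classical perimeter, because a set of almost constant mean curvature may be close to several tangent balls. This obstruction is real: del Pino, Frank and Musso \cite{dPFM} recently constructed, in Gamow's model, axially symmetric critical points of small volume made of two spheres and a neck. The question is therefore to find {\em all} the critical points of small volume. Here we reduce it to a finite-dimensional problem, under a bound on the isoperimetric ratio
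\[
Q(E):=\frac{P(E)^n}{n^n|B_1|\,|E|^{n-1}} .
\]
This ratio equals $N$ for a union of $N$ disjoint equal balls.

Let $F_\eps$ be the functional $F$ with the double integral multiplied by $\eps$. Then $F(rE)=r^{n-1}F_\eps(E)$ with $\eps=r^{n+1-\alpha}$. By a critical point of $F_\eps$ we mean a bounded open set $E$ of class $C^2$, not necessarily connected, such that
\begin{equation}\label{EL}
H_E+2\eps V_E \mbox{ is constant on }\partial E,\qquad V_E(x):=\int_E\frac{dy}{|x-y|^\alpha}.
\end{equation}
Here $H_E$ is the sum of the principal curvatures. Since $\alpha<n-1$, the functions $V_E$ and $\nabla V_E$ are bounded in terms of $|E|$ and are H\"older continuous. In particular $\partial E$ is of class $C^3$.

A {\em cluster} is a list $c=(c_1,\dots,c_N)$ of points of $\R^n$ with $|c_i-c_j|\ge2$ for $i\ne j$. A pair $\{i,j\}$ with $|c_i-c_j|=2$ is a {\em contact}. We set
\[
U_c:=\bigcup_iB_1(c_i),\qquad e_{ij}:=\frac{c_j-c_i}{|c_j-c_i|},\qquad
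W(c):=\sum_{i\ne j}\iint_{B_1(c_i)\times B_1(c_j)}\frac{dx\,dy}{|x-y|^\alpha}.
\]
The function $W$ is of class $C^2$ on $\R^{nN}$. Keeping the set of contacts fixed, let
\[
\mathcal L(c,t):=W(c)+\sum_{\rm contacts}t_{ij}\big(|c_i-c_j|-2\big).
\]
The cluster is {\em balanced} if $\nabla\mathcal L(c,t)=0$ for some tensions $t_{ij}=t_{ji}\ge0$, that is, if
\begin{equation}\label{BAL}
\nabla_{c_i}W(c)=\sum_jt_{ij}\,e_{ij}\qquad\mbox{for every }i.
\end{equation}
Let $\mathcal K\subset\R^{nN}$ be the space of the vectors $(K(c_1),\dots,K(c_N))$, where $K$ is an infinitesimal rigid motion. A balanced cluster is {\em nondegenerate} if $t_{ij}>0$ at every contact and the kernel of $D^2\mathcal L(c,t)$ is $\mathcal K\times\{0\}$. In this case \eqref{BAL} determines $t$.

Our main result is the following.

\begin{theorem}\label{MAIN}
{\rm (i)} Consider a sequence of critical points of $F$ with volumes tending to zero and with $Q$ bounded. Along a subsequence, $Q$ tends to an integer $N$ and the sets, dilated to volume $N|B_1|$ and translated, converge in $L^1$ to $U_c$ for a balanced cluster $c$. Their boundaries have the structure described in Theorem~\ref{NECK} below.

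{\rm (ii)} Let $c$ be a nondegenerate balanced cluster of $N$ points. For every small $\eps>0$ there is a critical point $E_\eps$ of $F_\eps$, of volume $N|B_1|$, such that $E_\eps\to U_c$ in $L^1$ and $Q(E_\eps)\to N$ as $\eps\to0$.

{\rm (iii)} Let $c$ be as in {\rm (ii)} and let $\eps_k\to0$. If $E_k$ are critical points of $F_{\eps_k}$, with volume $N|B_1|$ and bounded perimeters, and $E_k\to U_c$ in $L^1$, then $E_k$ is congruent to $E_{\eps_k}$ for large $k$.
\end{theorem}

For $N\le3$ the balanced clusters are easy to list, and all of them are nondegenerate. This gives:

\begin{corollary}\label{FOUR}
Let $Q_o\in(3,4)$. For every sufficiently small volume, $F$ has exactly four critical points with $Q\le Q_o$, up to congruence. They are the ball, two almost round spheres joined by a neck, three in a row joined by two necks, and three at the vertices of an equilateral triangle joined by three necks.
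\end{corollary}

In particular, for small volume the double sphere of \cite{dPFM} is the unique nonspherical equilibrium of least energy in Gamow's model.

The proof rests on a description of what happens where two bubbles touch. As in \cite{CFMN,DNV}, we measure the variation of the mean curvature by
\[
\delta(E):=\sup_{x,y\in\partial E,\ x\ne y}\frac{|H_E(x)-H_E(y)|}{|x-y|}.
\]

\begin{theorem}\label{NECK}
Let $E_k$ be nonempty open sets of class $C^3$, contained in a fixed ball, with $H_{E_k}\to n-1$ uniformly and $\delta(E_k)\to0$. Let $\sigma\in(0,1)$. Along a subsequence, $\partial E_k$ converges to $\partial U_c$ for some cluster $c$, in the Hausdorff distance and, away from the contact points, in $C^{2,\sigma}$ with multiplicity one. Near each contact point $p=(c_i+c_j)/2$, one of the following holds.
\begin{itemize}
\item[{\rm (a)}] $\partial E_k$ consists of two disjoint graphs, which converge in $C^{2,\sigma}$ to the two spheres.
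\item[{\rm (b)}] There are $p_k\to p$ and $a_k>0$, with $a_k^{n-2}\le C\delta(E_k)$, such that $(\partial E_k-p_k)/a_k$ converges in $C^{2,\sigma}_{\rm loc}$, with multiplicity one, to the catenoid with center $0$, waist radius $1$ and axis $e_{ij}$.

Moreover, let $\rho$ be the distance from the line $p_k+\R e_{ij}$. For some $\Lambda>0$, the part of $\partial E_k$ near $p$ with $\rho\le\Lambda a_k$ lies in $B_{Ca_k}(p_k)$. The part with $\Lambda a_k\le\rho\le1/\Lambda$ consists of two graphs $f_\pm$ over $e_{ij}^\perp$ with $|\nabla f_\pm|\le1$ and
\begin{equation}\label{DEC}
|D^2f_\pm|+\rho^\sigma[D^2f_\pm]_\sigma\le C\,(1+a_k\rho^{-2}),
\end{equation}
where the seminorm is taken on balls of radius comparable to $\rho$.
\end{itemize}
\end{theorem}

Convergence to a union of balls is due to Ciraolo and Maggi \cite{CM}, and we use the version of Julin and Niinikoski \cite{JN}. The new part of Theorem~\ref{NECK} is the alternative at the contact points, where the density is two and Allard's theorem does not apply. It determines the topology of $\partial E_k$. For instance, if $n=3$ and $\partial E_k$ is connected, its genus is the number of necks minus $N-1$. Catenoidal necks are known to appear in limits of constant mean curvature hypersurfaces of bounded index \cite{BST}. Here neither the index nor the genus is assumed to be bounded.

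We prove Theorem~\ref{NECK} by Alexandrov's reflection method, applied at the smallest scale outside which the boundary consists of two graphs. The treatment of the two sheets follows Schoen's characterization of the catenoid \cite{S}. Since the mean curvature is not constant, we replace planes by large spheres: the inversion changes the mean curvature by an amount that has the right sign and dominates the error. Spherical reflection, together with a maximum principle for the inverted mean curvature, was used by McCuan \cite{Mc} when the mean curvature is constant. The approximate solutions and the balancing argument for Theorem~\ref{MAIN}(ii) follow the ideas of Kapouleas \cite{K}, and the flux is that of \cite{KKS}. We make no claim about sequences with $Q\to\infty$, nor about existence or uniqueness at degenerate clusters.

\medskip

Section~\ref{secest} contains the estimates near a contact point. Theorem~\ref{NECK} is proved in Section~\ref{secneck}, Theorem~\ref{MAIN} in Section~\ref{secmain}, and Corollary~\ref{FOUR} in Section~\ref{secfour}. From now on $m:=n-1$, the outer normal is $\nu$, the second fundamental form is $A$, and $\gamma_m$ is the area of the unit sphere of $\R^m$.

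\section{Estimates near a contact point}\label{secest}

Let $E_k$ be as in Theorem~\ref{NECK}. We pass to subsequences freely and often omit $k$. We write $\Sigma:=\partial E_k$ and $\delta:=\delta(E_k)$, and we extend $H:=H_{E_k}$ to a $\delta$-Lipschitz function on $\R^n$.

We use the following consequence of \cite[Theorem 1.2 and Remark 3.1]{JN}. Suppose that sets of class $C^2$ have perimeters bounded above and volumes bounded below, and that $\|H-\lambda_k\|_{L^m}\to0$ for some constants $\lambda_k$. Then $1/C\le\lambda_k\le C$. Moreover, there are $N\le C$ disjoint balls of radius $m/\lambda_k$ such that the set lies between the unions of the concentric balls of radii $m/\lambda_k\pm o(1)$, and its perimeter differs from theirs by $o(1)$.

In our case $mP(E)=\int_E{\rm div}(Hx)\le C|E|$, so the isoperimetric inequality gives the required bounds. Hence $E_k\to U_c$ in $L^1$ and $P(E_k)\to P(U_c)$, for some cluster $c$. By Reshetnyak's theorem $\Sigma\to\partial U_c$ as varifolds, with multiplicity one. The monotonicity formula, Allard's theorem \cite{Si} and the Schauder estimates give the first assertion of Theorem~\ref{NECK}. The monotonicity formula also bounds the area of $\Sigma$ in any ball of radius $r$ by $Cr^m$.

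Fix a contact point. Choose coordinates $x=(x',x_n)$ in which it is the origin and the two centers are $\pm e_n$. Let $r_0:=1/100$. Until further notice we only consider the part of $\Sigma$ in the cylinder $\{|x'|\le r_0,\ |x_n|\le r_0\}$.

Call a point of $\Sigma$ {\em steep} if $|\nu'|\ge1/2$ there. If the steep points project to at most one point of $\R^m$, then $|\nu'|\le1/2$ everywhere, by continuity. In this case $\Sigma$ covers the disc and consists of two graphs of bounded slope, so alternative (a) follows from elliptic estimates.

We therefore assume that the smallest closed ball of $\R^m$ containing the projections of the steep points has radius $d=d_k>0$. Its radius and center tend to zero, and we translate the center to the origin. Over $\{d<|x'|\le r_0\}$ the set $\Sigma$ consists of two graphs $f_-<f_+$ with $|\nabla f_\pm|\le1$, and $E$ lies above $f_+$ and below $f_-$. Thus
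\[
\mathcal Mf_\pm:={\rm div}\frac{\nabla f_\pm}{\sqrt{1+|\nabla f_\pm|^2}}=\pm H(x',f_\pm).
\]

\begin{lemma}\label{HEIGHT}
After a vertical translation, $\Sigma\cap\{|x'|\le2d\}\subset B_{Cd}$.
\end{lemma}

\begin{proof}
Let $\bar x\in\Sigma$ with $|\bar x'|\le2d$, and let $\phi:=|x'|^2-(x_n-\bar x_n)^2/2$. On the set $\Sigma\cap\{|x'|\le2d,\ |x_n-\bar x_n|\le3d\}$ we have $\Delta_\Sigma\phi\ge2(m-1)-1-Cd>0$. Also $\phi(\bar x)\ge0$, while $\phi<0$ on the top and bottom faces. So this set meets $\{|x'|=2d\}$. In other words, $\bar x_n$ is within $3d$ of a value taken by $f_+$ or $f_-$ on $\{|x'|=2d\}$.

It remains to show that $f_+-f_-\le Cd$ on this sphere. If not, then along a subsequence $\Sigma$ splits into two disjoint closed pieces, each containing one of the graphs. Each piece converges to a spherical cap as a varifold of multiplicity one, and so in $C^1$, by Allard's theorem. Then there are no steep points, a contradiction.
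\end{proof}

Next we compare $f_+$ with a solution on the whole disc. Set
\[
h_+(x'):=H\big(x',\chi(x')f_+(x')\big)-C_1\delta\,(2d-|x'|)_+,\qquad \chi:=\min\{1,(|x'|/d-1)_+\}.
\]
This function is $C\delta$-Lipschitz. If $C_1$ is large, Lemma~\ref{HEIGHT} gives $h_+(x')\le H(x)$ whenever $x\in\Sigma$ satisfies $|x'|\le d$ or lies on the graph of $f_+$. By the implicit function theorem there is a solution $g_+$ of
\[
\mathcal Mg_+=h_+\ \mbox{ for }|x'|<r_0,\qquad g_+=f_+\ \mbox{ for }|x'|=r_0,
\]
which converges in $C^{2,\sigma}$ to $1-\sqrt{1-|x'|^2}$.

For $|x'|>2d$, the difference $u_+:=g_+-f_+$ solves a uniformly elliptic equation ${\rm div}(\mathsf A\nabla u_+)=0$. The coefficients are bounded in $C^{1,\sigma}$ at the scale $|x'|$. Define $\omega_+$ by
\[
\omega_+\,d^{m-1}:=-\int_{|x'|=R}\mathsf A\nabla u_+\cdot\frac{x'}R .
\]
This does not depend on $R>2d$, and the choice $R=3d$ shows that $|\omega_+|\le C$. We define $g_-$, $u_-:=f_--g_-$ and $\omega_-$ symmetrically.

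\begin{lemma}\label{COMP}
Let $\underline u(R):=\min_{|x'|=R}u_+$. For $2d\le R\le r_0$,
\begin{equation}\label{BAR}
x_n\le g_+(x')-\underline u(R)\qquad\mbox{for all $x\in\Sigma$ with }|x'|\le R.
\end{equation}
Moreover $\omega_+\ge0$ and, for $4d\le r=|x'|\le r_0/2$,
\begin{equation}\label{GRAD}
r|\nabla u_+|+r^2|D^2u_+|+r^{2+\sigma}[D^2u_+]_\sigma\le C\omega_+d.
\end{equation}
The symmetric statements hold for $u_-$.
\end{lemma}

\begin{proof}
If \eqref{BAR} fails, then for some $t>0$ the graph of $g_+-\underline u(R)+t$ touches $\Sigma\cap\{|x'|\le R\}$ from above, at an interior point. Near that point $\Sigma$ is a graph with $E$ above it, so it satisfies $\mathcal Mf\ge h_+$. By the strong maximum principle the touching set is open and closed in the graph. This is impossible, since there is no touching at $|x'|=R$.

Write $u:=u_+$. By \eqref{BAR}, $u\ge\underline u(R)$ for $2d\le|x'|\le R$. In particular $u\ge0$, and $\omega_+\ge0$ because $u$ vanishes at $|x'|=r_0$. Let
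\[
D:=\max\{\underline u(R)-\underline u(2R):\ 3d\le R\le r_0/2\}.
\]
Harnack's inequality for $u-\underline u(2R)$ on the annuli $\{2R/3<|x'|<2R\}$ gives $|x'||\nabla u|\le CD$ for $3d\le|x'|\le r_0/2$. It also gives $u\le CD$ at $|x'|=r_0/2$. By the maximum principle and boundary estimates, the gradient bound then holds up to $|x'|=r_0$.

Let $R$ attain the maximum, and let $T$ be the truncation of $u$ between the levels $\underline u(2R)$ and $\underline u(R)$. On $\{R\le|x'|\le2R\}$ the function $T$ has oscillation $D$ and Lipschitz constant at most $CD/R$. It equals $\underline u(R)$ at $|x'|=R$ and $\underline u(2R)$ at $|x'|=r_0$. The Poincar\'e inequality and an integration by parts give
\[
C^{-1}D^2R^{m-2}\le\int_{R<|x'|<r_0}\mathsf A\nabla u\cdot\nabla T=D\,\omega_+d^{m-1}.
\]
Since $m\ge2$, we get $D\le C\omega_+d$. Now \eqref{GRAD} follows from the Schauder estimates.
\end{proof}

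We now blow up at the scale $d$. Since $\nabla g_\pm(0)\to0$, a rotation by an angle $o(1)$ makes the slopes of the two corresponding tangent planes opposite, say $\pm b_k$, with $b_k\to0$. Let
\[
\eta:=d+|b_k|+\omega_++\omega_-\le C,\qquad
(\kappa,b,\tau_+,\tau_-):=\lim_{k\to\infty}\frac{(d,b_k,\omega_+,\omega_-)}{\eta}.
\]
Then $\kappa+|b|+\tau_++\tau_-=1$. Let $\eta_\infty:=\lim\eta$, and note that $\kappa=0$ and $b=0$ if $\eta_\infty>0$.

We perform this rotation and dilate by $1/d$, keeping the names $E$, $\Sigma$ and $H$. Now $H=md\,(1+o(1))$, and the Lipschitz constant of $H$ is at most $\delta d^2$. Let $\Gamma$ be a radial function on $\R^m\setminus\{0\}$ with $\nabla\Gamma(x')=x'/(\gamma_m|x'|^m)$.

\begin{lemma}\label{PROFILE}
Over any compact subset of $\{|x'|>4\}$, the two sheets are the graphs $x_n=l_\pm\pm\eta P_{\pm,k}(x')$, where the constants $l_\pm=l_{\pm,k}$ are bounded and
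\[
P_{\pm,k}\to P_\pm=\frac\kappa2|x'|^2+b\cdot x'+U_\pm\qquad\mbox{in }C^1_{\rm loc}.
\]
For some $q_\pm\in\R^m$ we have, as $|x'|\to\infty$,
\begin{equation}\label{EXP}
U_\pm={\rm const}+\tau_\pm\Gamma+\frac{q_\pm\cdot x'}{|x'|^m}+o(|x'|^{1-m}),
\end{equation}
and the gradient of the remainder is $o(|x'|^{-m})$. If $R\ge5$ and $x_k\in\Sigma$ tend to a point $x$ with $|x'|<R$, then
\begin{equation}\label{ENV}
\limsup_{k\to\infty}\ \pm\frac{(x_k)_n-l_\pm}\eta\le\frac\kappa2|x'|^2+b\cdot x'+\max_{\partial B_R}U_\pm .
\end{equation}
Finally, if $\kappa=0$ and $b=0$, then $\tau_+=\tau_-=1/2$ and $q_+=q_-$.
\end{lemma}

\begin{proof}
In the original coordinates, $\nabla g_\pm(dx')=\nabla g_\pm(0)\pm dx'+o(d)$ for bounded $x'$. By \eqref{GRAD}, the functions $-u_\pm(dx')/(\eta d)$ converge, up to additive constants, to functions $U_\pm$ with $|\nabla U_\pm|\le C/|x'|$. The rotation moves the points of $B_{Cd}$ by $o(d)$, and it acts on slopes by a map that tends to the identity in $C^1$. This proves the convergence, and \eqref{ENV} is the limit of \eqref{BAR}.

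The field $\nabla U_\pm/\sqrt{1+\eta_\infty^2|\nabla U_\pm|^2}$ is divergence free and has flux $\tau_\pm$. If $|\nabla U_\pm|=O(|x'|^{-\beta})$ with $\beta\ge1$, then $\Delta U_\pm=O(|x'|^{-3\beta-1})$. Thus $U_\pm$ is a harmonic function plus a term whose gradient is $O(|x'|^{-\beta'})$, for any $\beta'<3\beta$. Starting from $\beta=1$ we reach $\beta=m-1$. Since $3(m-1)>m$, this gives \eqref{EXP}.

Suppose that $\kappa=0$ and $b=0$. Let $S:=\Sigma\cap\{|x'|\le R\}$, with outer conormal $\vec n$. For every infinitesimal rigid motion $K$,
\[
\int_{\partial S}K\cdot\vec n=-\int_SH\,K\cdot\nu=O(d)=o(\eta).
\]
Take $K=e_n$ and $K=x_ie_n-x_ne_i$. Writing $v:=\sqrt{1+|\nabla f|^2}$, a sheet $f$ contributes to the left-hand side the quantities
\[
\int_{|x'|=R}\frac{\partial_rf}{v}\qquad\mbox{and}\qquad
\int_{|x'|=R}\Big(\frac{x_i\,\partial_rf}{v}-f\Big(\frac{v\,x_i}R-\frac{\partial_if\,\partial_rf}{v}\Big)\Big).
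\]
Divide by $\eta$, and let first $k\to\infty$ and then $R\to\infty$. When $\eta\to0$, the constants $l_\pm$ contribute only $O(\eta^2)$ to these integrals. By \eqref{EXP}, the limits are $\pm\tau_\pm$ and $\mp\gamma_m(q_\pm)_i$. Hence $\tau_+=\tau_-$ and $q_+=q_-$.
\end{proof}

\section{Proof of Theorem~\ref{NECK}}\label{secneck}

We continue to work in the dilated coordinates. We choose a point $y\in\R^m$ and a unit vector $e\in\R^m$ as follows.
\begin{itemize}
\item[(I)] If $\kappa>0$, then $y:=-b/\kappa$ and $e$ is arbitrary.
\item[(II)] If $\kappa=0$ and $b\ne0$, then $y$ is arbitrary and $e\cdot b>0$.
\item[(III)] If $\kappa=0$ and $b=0$, then $y:=-2\gamma_mq_\pm$ and $e$ is arbitrary. In this case $P_\pm={\rm const}+\frac12\Gamma(x'-y)+o(|x'|^{1-m})$.
\end{itemize}
The next lemma holds also among the steep points, where nothing is known yet about $\Sigma$.

\begin{lemma}\label{REFL}
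If $x_k\in\Sigma$ tend to a point $\bar x$ with $(\bar x'-y)\cdot e>0$, then $\liminf\nu(x_k)\cdot e\ge0$.
\end{lemma}

\begin{proof}
Translate $y$ to the origin and let $t_0:=\bar x'\cdot e/2$.

\smallskip\noindent{\em Step 1. Inequalities on a large cylinder.}
Let $R>|\bar x'|$ be large. Define $\bar P_\pm:=P_\pm$ for $|x'|\ge R/2$. For $|x'|<R/2$, let $\bar P_\pm$ be the upper bound given by \eqref{ENV} with radius $2R/3$. We claim that, for some $c_0>0$,
\begin{equation}\label{LAT}
\partial_eP_\pm(x')-\kappa\,(x'\cdot e-t)\ge c_0,\qquad
P_\pm(x')-\bar P_\pm(x^*)\ge c_0\,(x'\cdot e-t)
\end{equation}
whenever $|x'|=R$ and $x'\cdot e\ge t\ge t_0/2$. Here $x^*:=x'-2(x'\cdot e-t)e$, so that $R^2-|x^*|^2=4t\,(x'\cdot e-t)$.

In the three cases, the first expression in \eqref{LAT} is at least
\[
\kappa t-CR^{-m},\qquad b\cdot e-CR^{-1},\qquad \frac{t}{2\gamma_mR^{m}}-o(R^{-m}),
\]
respectively. These are positive for large $R$. If $|x^*|\ge R/2$, we estimate the remainders along a path from $x'$ to $x^*$ outside $B_{R/2}$, of length at most $C|x'-x^*|$. This bounds the second expression from below by $2(x'\cdot e-t)$ times the same three quantities. If $|x^*|<R/2$, then $R/4\le x'\cdot e-t\le R$, and the second expression is at least
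\[
\tfrac38\kappa R^2-C,\qquad \tfrac12(b\cdot e)R-C,\qquad C^{-1}R^{2-m}-o(R^{2-m}).
\]
This proves \eqref{LAT}. We fix $R$, and from now on constants may depend on it.

Choose $\ell_k\to\infty$ with $\ell_k\delta\to0$, and set $L:=\ell_k/d$ and $\delta':=\delta d^2$. Since $d\le\eta$,
\begin{equation}\label{SCALES}
1/L=o(\eta)\qquad\mbox{and}\qquad L\delta'=o(\eta).
\end{equation}
Let $Z:=\{|x'|\le R,\ |x_n|\le R'\}$, with $R'$ fixed so that $S:=\Sigma\cap\{|x'|\le R\}$ lies in $\{|x_n|\le R'-1\}$. Set
\[
q:=-Le,\qquad \xi(x):=|x-q|-L,\qquad \mathcal N(x):=\frac{(x-q)\cdot\nu(x)}L .
\]
Let $x^t$ be the image of $x$ under the inversion in the sphere $\{\xi=t\}$. On $Z\cap\{\xi\ge t\ge t_0\}$ we have
\[
\xi=x\cdot e+O(1/L),\qquad x^t=x-2(\xi-t)\big(e+O(1/L)\big),
\]
and $\mathcal N=\nu\cdot e+O(1/L)$ on $S$. So $x^t$ differs by $o(\eta)(\xi-t)$ from the reflection of $x$ in a plane $\{x\cdot e=t+O(1/L)\}$.

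By Lemma~\ref{PROFILE} and the second inequality in \eqref{LAT}, a point of the lateral boundary of $Z$ with $\xi>t$ which is on or above the upper sheet is mapped strictly above $\Sigma$. The symmetric statement holds for the lower sheet. Therefore, for large $k$,
\begin{equation}\label{BD1}
x^t\in E\qquad\mbox{if $x\in\overline E\cap\partial Z$ and }\xi(x)>t\ge t_0 .
\end{equation}
Let also
\[
h:=\frac{H(0)}m,\qquad w:=\frac{|x-q|^2-(L+t)^2}{2L},\qquad \zeta:=\mathcal N-hw .
\]
Then $w=x\cdot e-t+O(1/L)$ and $h=\kappa\eta+o(\eta)$. On $\partial S$ we have $\nu\cdot e=\eta\,\partial_eP_{\pm,k}/\sqrt{1+\eta^2|\nabla P_{\pm,k}|^2}$, and $\eta\to0$ if $\kappa>0$. So the first inequality in \eqref{LAT} gives, for some $c_1>0$,
\begin{equation}\label{BD2}
\mathcal N\ge\zeta\ge c_1\eta\qquad\mbox{on }\partial S\cap\{\xi\ge t\},\mbox{ for }t\ge t_0 .
\end{equation}

\smallskip\noindent{\em Step 2. The inverted mean curvature.}
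Let $t\ge t_0$, and assume that $\mathcal N\ge0$ on $S_t:=S\cap\{\xi\ge t\}$. Let $H^t$ be the mean curvature of the inverted set. We claim that, for $k$ large independently of $t$,
\begin{equation}\label{STRICT}
H^t(x^t)<H(x^t)\qquad\mbox{for all $x\in S$ with }\xi(x)>t .
\end{equation}
The standard identities for $|x-q|^2$ and $(x-q)\cdot\nu$ read
\[
\Delta_\Sigma w=\frac mL-H\mathcal N,\qquad
\Delta_\Sigma\mathcal N=\frac{H+(x-q)\cdot\nabla_\Sigma H}L-|A|^2\mathcal N .
\]
Since $|A|^2\ge H^2/m$, $|H-mh|\le C\delta'$ and $0\le\mathcal N\le2$, they imply that $\Delta_\Sigma\zeta\le C\delta'$ on $S_t$.

Let $\phi:=c_2\eta\,(w+w^2)$, with $c_2>0$ small and fixed. Then $\zeta\ge\phi$ on $\partial S\cap S_t$ by \eqref{BD2}, and on $S\cap\{\xi=t\}$ because $w=0$ there. Suppose that $\zeta-\phi$ has a negative minimum on $S_t$. At the minimum point $\mathcal N<hw+\phi\le1/2$, so that
\[
|\nabla_\Sigma w|^2=\frac{|x-q|^2}{L^2}-\mathcal N^2\ge\frac12 .
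\]
As $\Delta_\Sigma w=o(1)$, we find $\Delta_\Sigma\phi\ge c_2\eta/2>C\delta'\ge\Delta_\Sigma\zeta$ at that point. This is impossible at an interior minimum. Hence $\zeta\ge c_2\eta w$ on $S_t$.

The mean curvature transforms under inversion by
\[
H^t(x^t)=\frac{|x-q|^2H(x)-2m\,(x-q)\cdot\nu}{(L+t)^2}
=H(x)+\frac{2L}{(L+t)^2}\big((H(x)-mh)w-m\zeta\big).
\]
Since $|x-x^t|\le Cw$, we obtain $H^t(x^t)-H(x^t)\le(C\delta'-c_2\eta/L)\,w$. By \eqref{SCALES}, this proves \eqref{STRICT}.

\smallskip\noindent{\em Step 3. Moving the spheres.}
Let $\mathcal T$ be the set of the $t\ge t_0$ for which some $x\in\overline E\cap Z$ satisfies $\xi(x)>t$ and $x^t\notin E$.

Suppose that $\mathcal N(x)<0$ at a point $x\in S_{t_0}$. By \eqref{BD2}, $x$ is interior to $Z$. The ray from $q$ enters $E$ transversally at $x$, so every $t$ slightly larger than $\xi(x)$ belongs to $\mathcal T$. It is therefore enough to prove that $\mathcal T$ is empty: then $\mathcal N\ge0$ on $S_{t_0}$, which gives the lemma.

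Otherwise, let $t:=\sup\mathcal T$. By the previous remark $\mathcal N\ge0$ on $S_t$, so \eqref{STRICT} holds. By continuity, the inversion maps $\overline E\cap Z\cap\{\xi>t\}$ into $\overline E$. Take $t_j\in\mathcal T$ tending to $t$, with corresponding points $x_j\to x$.

If $\xi(x)>t$, then $x^t\notin E$, and $x$ is interior to $Z$ by \eqref{BD1}. Since the inversion is an open map, both $x$ and $x^t$ lie on $\Sigma$. The inverted set touches $\Sigma$ from inside at $x^t$, so $H^t(x^t)\ge H(x^t)$. This contradicts \eqref{STRICT}.

If $\xi(x)=t$, then $x\in\Sigma$. The mean value theorem, applied to a defining function of $E$ on the segments from $x_j^{t_j}$ to $x_j$, gives $\mathcal N(x)\le0$. So $\mathcal N(x)=0$, and $x$ is interior to $Z$ by \eqref{BD2}. Near $x$, the hypersurface $\Sigma\cap\{\xi\le t\}$ and the image of $S_t$ have the same boundary, are tangent at $x$, and are ordered. Write them as graphs over the tangent plane. By \eqref{STRICT} and the Lipschitz continuity of $H$, their nonnegative difference is a strict supersolution of a linear elliptic equation with bounded coefficients. It vanishes at the boundary point $x$ together with its gradient, which contradicts Hopf's lemma.
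\end{proof}

We now identify the blow-up. In cases (I) and (III) let $Y$ be the line $\{x'=y\}$, and in case (II) let $Y:=\emptyset$. By Lemma~\ref{REFL}, if $x_k\to x\notin Y$, then every limit of $\nu'(x_k)$ is parallel to $x'-y$, or to $b$ in case (II).

It follows that $|A|$ is locally bounded outside $Y$, uniformly in $k$. Otherwise, the usual choice of points of almost maximal curvature and a further dilation produce a minimal hypersurface with $|A|=1$ at some point, whose normal lies in a fixed two-dimensional plane. Its second fundamental form has rank at most one and trace zero, which is absurd.

The hypersurfaces $\Sigma$ converge to a stationary varifold $\mathcal V$. Outside $Y$, the curvature and area bounds show that $\mathcal V$ is locally a finite sum of smooth minimal graphs. Outside a compact set, $\mathcal V$ consists of the limits of the two sheets.

If $\eta_\infty=0$, these limits are contained in two horizontal hyperplanes, possibly equal, and we call $\mathcal V_0$ the sum of the hyperplanes. If $\eta_\infty>0$, we are in case (III). The upper sheet is then a nonflat minimal graph, radial about $y$, and we call $\mathcal V_0$ the complete catenoid containing it. In both cases unique continuation outside $Y$ gives $\mathcal V\ge\mathcal V_0$. As $\mathcal V_0$ has two ends, $\mathcal V-\mathcal V_0$ is a stationary varifold with compact support. Hence $\mathcal V=\mathcal V_0$.

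If $\eta_\infty=0$, then $\nu'\to0$ locally uniformly outside $Y$. So the projections of the steep points are contained in a ball of radius $o(1)$. This contradicts the definition of $d$, according to which the smallest such ball has radius $1+o(1)$ in the present coordinates.

Therefore $\mathcal V$ is a catenoid of multiplicity one, and the convergence is in $C^{2,\sigma}_{\rm loc}$ by Allard's theorem. We return to the original coordinates. We have found $p_k$ and $a_k$ as in (b), with $a_k$ comparable to $d_k$. Lemma~\ref{HEIGHT} and \eqref{GRAD} give the second part of (b).

It remains to bound $a_k$. Consider the whole of $\partial E_k$, and write $a_{ij}$ for the radius of the neck at the contact $\{i,j\}$. Cut $E_k$ at each neck along the small disc $D_{ij}$ in the hyperplane through $p_k$ orthogonal to $e_{ij}$. This divides $E_k$ into pieces $E^i\to B_1(c_i)$. Let $\vec n$ be the outer conormal of $\partial E^i\cap\partial E_k$. By the convergence to the catenoid,
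\[
\Phi_{ij}:=\int_{\partial D_{ij}}\vec n-e_{ij}\int_{D_{ij}}H=\gamma_m\,a_{ij}^{m-1}\big(e_{ij}+o(1)\big).
\]
Moreover $\Phi_{ji}=-\Phi_{ij}$. The identity $\Delta_\Sigma x=-H\nu$ and the divergence theorem give
\begin{equation}\label{FLUX}
\sum_j\Phi_{ij}=-\int_{E^i}\nabla H .
\end{equation}
Taking the scalar product with $-c_i$ and summing over $i$, we find $2\sum_{\rm necks}\Phi_{ij}\cdot e_{ij}\le C\delta$. All the terms are positive, so $a_{ij}^{n-2}\le C\delta$. This completes the proof of Theorem~\ref{NECK}.

\section{Proof of Theorem~\ref{MAIN}}\label{secmain}

\subsection*{The limit cluster}

Dilate the sets in (i) to unit volume. They solve \eqref{EL} with $\eps\to0$ and have bounded perimeters. By the result of \cite{JN} recalled in Section~\ref{secest}, along a subsequence they are close to unions of $N$ disjoint equal balls, and $Q\to N$. Let $E_k$ be the sets dilated to volume $N|B_1|$, and let $\eps_k$ be the corresponding parameters. Then $H_{E_k}\to m$ and $\delta(E_k)\le C\eps_k$.

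The diameters are bounded. Otherwise a hyperplane disjoint from $\overline{E_k}$, with normal $e$, separates $E_k$ into two nonempty parts $E'$ and $E''$. Multiplying \eqref{EL} by $e\cdot\nu$ and integrating on $\partial E'$, we get $\int_{E'}\partial_eV_{E''}=0$. But this integrand has a strict sign.

So Theorem~\ref{NECK} applies after a translation. Let $t_{ij}:=\lim\gamma_ma_{ij}^{m-1}/\eps_k$ at the contacts with a neck, and $t_{ij}:=0$ at the others. In \eqref{FLUX} we may use the extension $H={\rm const}-2\eps_kV_{E_k}$. Dividing by $\eps_k$, we obtain in the limit
\[
\sum_jt_{ij}e_{ij}=2\int_{B_1(c_i)}\nabla V_{U_c}=\nabla_{c_i}W(c).
\]
This proves (i).

\subsection*{The approximate solution}

Let $(c,t)$ be nondegenerate and set $a:=\eps^{1/(m-1)}$. For each contact, let $a_{ij}$ now denote the small positive solution of $\gamma_m(a_{ij}^{m-1}-a_{ij}^m)=\eps t_{ij}$. It is comparable to $a$. Let $\chi$ be a smooth cutoff equal to $1$ for $r\le r_0/2$ and to $0$ for $r\ge r_0$. Define $g(r)$ for $r\ge a_{ij}$ by
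\[
g(a_{ij})=0,\qquad \frac{g'}{\sqrt{1+g'^2}}=r+\frac{\eps t_{ij}}{\gamma_m}\,\chi(r)\,r^{1-m}.
\]
The radial graphs $\pm g$ form a smooth neck, which is a piece of a Delaunay hypersurface of mean curvature $m$ where $\chi=1$. For $r\ge r_0$ they lie on two unit spheres, whose centers are at distance $2+O(a|\log a|)$.

By nondegeneracy, the gradients of the contact distances $|c_i-c_j|$ are linearly independent. So there are centers $c^\eps=c+O(a|\log a|)$ realizing all these distances. Joining the unit spheres centered at $c^\eps$ by the necks, we obtain an embedded hypersurface $M$. Its mean curvature is $m+O(\eps)$ in $C^2$, and it encloses the volume $N|B_1|+O(a|\log a|)$. The waists divide $M$ into pieces $M_1,\dots,M_N$.

Let $\rho$ be a smooth function on $M$, equal to $r$ on the necks $\{r\le2r_0\}$ and comparable to $1$ elsewhere. Set
\[
\theta:=\rho^{1/2}+(a/\rho)^{1/2}.
\]
The formula for $g$ gives $|\nabla^lA|\le C_l\,\theta^2\rho^{-1-l}$. Fix $\sigma\in(0,\min\{1,m-\alpha\})$ and define
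\[
\|f\|_*:=\sup_M\frac\rho\theta\big(|f|+\rho^\sigma[f]_\sigma\big),\qquad
\|u\|:=\sup_M\Big(\frac{|u|}\rho+|\nabla u|\Big)+\|\nabla^2u\|_* ,
\]
with seminorms taken on intrinsic balls of radius comparable to $\rho$.

Fix cutoffs $\chi_{ij}$ on $M$, with disjoint supports, equal to $1$ on the respective necks. Fix also nonzero smooth functions $\varphi_i\ge0$, supported in the spherical part of $M_i$ away from these supports. Our unknown is $v=(u,\beta,\mu,\lambda)$, with $\beta_{ij},\mu_i\in\R^n$ and $\lambda\in\R$. Its norm is $\|v\|:=\|u\|+|\beta|+|\mu|+|\lambda|$. It defines the displacement
\[
X:=u\nu+\sum_{\rm contacts}\chi_{ij}\beta_{ij},\qquad\mbox{with}\quad |X|+|\nabla X|+\|\nabla^2X\|_*\le C\|v\|.
\]
For small $v$, the map $x\mapsto x+X(x)$ is an immersion. We write $H_X$, $\nu_X$ and $dS_X$ for its mean curvature, normal and area element. Its volume ${\rm Vol}_X$ and its potential are defined with the winding number in place of the characteristic function, and $V_X(x)$ is the potential at $x+X(x)$. Set
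\[
\mathcal R:=H_X+2\eps V_X-m-\lambda,\qquad \mathcal F_i:=\frac1\eps\int_{M_i}\mathcal R\,\nu_X\,dS_X .
\]
By Stokes' theorem,
\begin{equation}\label{FORCE}
\mathcal F_i=G_i-\frac1\eps\sum_j\Phi_{ij}(v),\qquad G_i:=2\int_{M_i}V_X\,\nu_X\,dS_X .
\end{equation}
Here $\Phi_{ij}(v)$ is the integral of the conormal along the displaced waist, minus $m+\lambda$ times the vector area that this waist spans. By the choice of $a_{ij}$, we have $\Phi_{ij}(0)=\eps t_{ij}\,e_{ij}(c^\eps)$.

To remove the rigid motions and the redundancy between $u$ and $\beta$, we use the linear quantities
\[
\mathcal Z_i:=\Big(\int_M\varphi_i\,\nu\otimes\nu\Big)^{-1}\int_M\varphi_i\,u\,\nu,\qquad
\mathcal Y_{ij}:=a^{-m-1}\int_{\{r\le2a_{ij}\}}u\,\nu,
\]
the last integral being over the neck $\{i,j\}$. Let $\Pi$ be the orthogonal projection of $\R^{nN}$ onto $\mathcal K^\perp$, and define
\[
\Psi(v):=\Big(\mathcal R-\sum_i\varphi_i\,\mu_i\cdot\nu,\quad {\rm Vol}_X-N|B_1|,\quad \Pi\mathcal F+(1-\Pi)\mathcal Z,\quad\mathcal Y\Big).
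\]
We use the norm $\|\cdot\|_*$ on the first component and Euclidean norms on the others. The region enclosed by $M$ differs from $U_c$ only within distance $Ca|\log a|$ of $\partial U_c$. Since $\alpha<m$, it follows that $G_i(0)=\nabla_{c_i}W(c)+O(a|\log a|)$. So \eqref{BAL} gives
\begin{equation}\label{ERR}
\|\Psi(0)\|\le Ca|\log a|.
\end{equation}
Let $\mathsf L$ be the derivative of $\Psi$ at $0$, with the term $2\eps V_X$ omitted from the first component.

\begin{lemma}\label{LIP}
The Lipschitz constant of $\Psi-\mathsf L$ on $\{\|v\|\le r\}$ tends to zero as $(\eps,r)\to(0,0)$.
\end{lemma}

\begin{proof}
The function $H_X$ is linear in $(A,\nabla^2X)$, with coefficients depending smoothly on $\nabla X$, and $\|A\|_*\le C$. So $H_X$ has uniformly bounded second derivatives with respect to $v$. The same holds for the volume. It also holds for $\Phi_{ij}/\eps$, which after a dilation by $1/a$ is a smooth function of $\lambda$ and of the values of $u/a$ and $\nabla u$ on the waist.

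The immersed hypersurface is covered by a bounded number of uniformly Lipschitz graphs. So its winding number is bounded, and its area in a ball of radius $s$ is at most $Cs^m$. The derivative of $V_X$ in a direction $\dot X$ is the sum of two terms: the single layer potential with kernel $|x|^{-\alpha}$ and density $\dot X\cdot\nu_X$, and the product of $\dot X$ with the gradient of the volume potential. Since $\alpha+\sigma<m$, both are bounded in $C^{0,\sigma}$ by $C\|\dot v\|$. Thus $2\eps V_X$ has Lipschitz constant $O(\eps)$.

Finally, let $\eps_k\to0$, $\|v_k\|\to0$ and $\|\dot v_k\|=1$. Along a subsequence, $\dot X_k$ converges in $C^1_{\rm loc}$ away from the contact points, to a field $\dot X$ which is Lipschitz on each sphere. By the bounds just stated, small neighborhoods of the contact points contribute uniformly little to $DG_i(v_k)\dot v_k$. So this quantity converges to the derivative of $G_i$ at $\partial U_c$ in the direction $\dot X$. The limit is the same if $v_k$ is replaced by $0$, which completes the proof.
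\end{proof}

\begin{lemma}\label{INV}
For small $\eps$, the operator $\mathsf L$ is invertible and $\|\mathsf L^{-1}\|\le C$.
\end{lemma}

\begin{proof}
Let $J:=\Delta_M+|A|^2$. The first component of $\mathsf Lv$ is
\[
-J(X\cdot\nu)+X\cdot\nabla H_M-\lambda-\sum_i\varphi_i\,\mu_i\cdot\nu .
\]
There are as many scalar equations as scalar unknowns, so $\mathsf L$ is Fredholm of index zero. It is then enough to exclude sequences with $\eps\to0$, $\|v\|=1$ and $\mathsf Lv\to0$. Along such a sequence we may assume that $\beta$, $\mu$ and $\lambda$ converge, and we use the same names for the limits.

\smallskip\noindent{\em The spheres.}
On the $i$-th sphere, $X\cdot\nu$ tends to a bounded solution $w_i$ of
\[
(\Delta+m)w_i=-\lambda-\varphi_i\,\mu_i\cdot\nu
\]
away from the contact points. These singularities are removable. Testing with $\nu$ gives $\mu_i=0$, so $w_i=-\lambda/m+z_i\cdot\nu$ for some $z_i\in\R^n$. The volume equation gives $\lambda=0$. Near the contact $\{i,j\}$, the limit of $u$ is $(z_i-\beta_{ij})\cdot\nu$. It vanishes at the contact point, since $|u|\le\rho$. So $z_i-\beta_{ij}$ is orthogonal to $e_{ij}$, and it is the gradient of the limit at that point.

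\smallskip\noindent{\em The catenoids.}
After a dilation of the neck by $1/a_{ij}$, the function $u/a_{ij}$ tends to a Jacobi field on the catenoid with at most linear growth. Such a field is generated by a dilation, a translation and a rotation $x\mapsto\Omega x$, with $\Omega$ skew-symmetric. Indeed, these account for all the solutions of angular degree $0$ and $1$. A component of higher degree must decay at both ends faster than $\rho^{1-m}$, which is the positive radial factor of the horizontal translations. It then vanishes by the maximum principle.

The gradient of this Jacobi field tends to $-\Omega e_{ij}$ at the end facing $c_i$, and to $\Omega e_{ij}$ at the other end. On the other hand, $|\nabla^2u|\le\theta/\rho$. So $\nabla u$ oscillates by at most $C\Lambda^{-1/2}$ on each sheet of $\{\Lambda a\le\rho\le1/\Lambda\}$. Letting $\Lambda\to\infty$, we obtain $z_i-\beta_{ij}=-\Omega e_{ij}$ and $z_j-\beta_{ij}=\Omega e_{ij}$. That is,
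\begin{equation}\label{MATCH}
\beta_{ij}=\frac{z_i+z_j}2,\qquad \Omega e_{ij}=\frac{z_j-z_i}2,\qquad (z_j-z_i)\cdot e_{ij}=0 .
\end{equation}

\smallskip\noindent{\em The forces.}
The derivative of $\Phi_{ij}/\eps$ tends to $\dot t_{ij}e_{ij}+t_{ij}\Omega e_{ij}$, where $\dot t_{ij}$ is $(m-1)t_{ij}$ times the rate of the dilation. By the proof of Lemma~\ref{LIP}, the derivative of $(G_i)_i$ tends to $D^2W(c)z$. From \eqref{FORCE} and \eqref{MATCH} we deduce that
\[
D^2\mathcal L(c,t)\,(z,\dot t)\in\mathcal K\times\{0\}.
\]
The range of a symmetric matrix is orthogonal to its kernel, so this vector is zero. By nondegeneracy, $\dot t=0$ and $z\in\mathcal K$. Since $\mathcal Z\to z$, we also have $(1-\Pi)z=0$, and so $z=0$. By \eqref{MATCH}, $\beta=0$ and each Jacobi field is generated by a translation. The condition on $\mathcal Y$ forces it to vanish.

All the limits are therefore zero. By the Schauder estimates, the convergence is in $C^{2,\sigma}_{\rm loc}$, both on the punctured spheres and on the catenoids.

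\smallskip\noindent{\em The intermediate regions.}
If $f$ has compact support in $\R^m\setminus\{0\}$ and $\rho=|x'|$, then
\begin{equation}\label{CZ}
\|D^2f\|_*\le C\|\Delta f\|_* .
\end{equation}
To see this, write $f$ as the Newtonian potential of $\Delta f$. The weight $\theta/\rho$ is a positive combination of $\rho^{-1/2}$ and $\rho^{-3/2}$, and $0<1/2<3/2<m$. Hence the regions $\{|y'|<|x'|/2\}$ and $\{|y'|>2|x'|\}$ contribute at most $C\|\Delta f\|_*\,\theta/\rho$ to $D^2f(x')$. The local Schauder estimate handles the remaining annulus and the seminorm.

On each sheet of $\{\Lambda a\le\rho\le1/\Lambda\}$, the hypersurface $M$ is a graph with slope at most $C\theta^2\le C/\Lambda$. There $\|Ju\|_*\to0$ and $\|Ju-\Delta_{\R^m}u\|_*\le C/\Lambda$. We apply \eqref{CZ} to $u$ times a cutoff, which varies only on the first and last dyadic annuli. For fixed $\Lambda$, the cutoff errors tend to zero by the convergence just proved. So $\limsup\|\nabla^2u\|_*\le C/\Lambda$ on $M$, for every large $\Lambda$. Integrating outward from the catenoids, we also get $|\nabla u|+|u|/\rho\to0$ uniformly. This contradicts $\|v\|=1$.
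\end{proof}

\subsection*{Existence}

By Lemmas~\ref{LIP} and~\ref{INV}, \eqref{ERR} and the contraction principle, there is $r_1>0$ with the following property. For small $\eps$, the equation $\Psi(v)=0$ has exactly one solution with $\|v\|\le r_1$, and this solution satisfies $\|v\|\le Ca|\log a|$.

The corresponding immersion is an embedding. It is $C^1$-close to the identity, so we only need to check that the two sheets of a neck do not meet where $\rho\ge2a_{ij}$. Their distance there is at least $(a+\rho^2)/C\ge\sqrt a\,\rho/C$. Apart from the common translation $\beta_{ij}$, they are displaced by at most $Ca|\log a|\,\rho$, which is smaller.

It remains to show that $\mu=0$. Since $\mathcal R=\sum_i\varphi_i\,\mu_i\cdot\nu$, we have
\[
\eps\mathcal F_i=\Big(\int_M\varphi_i\,\nu\otimes\nu+o(1)\Big)\mu_i,\qquad\mbox{so that}\quad|\mu|\le C\eps|\mathcal F|.
\]
As $\Pi\mathcal F=0$, there is an infinitesimal rigid motion $K$, of size at most $C|\mathcal F|$, with $K(c_i)=\mathcal F_i$ for all $i$. On the sphere centered at $c_i$ we have $K\cdot\nu=K(c_i)\cdot\nu$. The invariance of the energy and of the volume gives
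\[
0=\int_M\mathcal R\,K(x+X)\cdot\nu_X\,dS_X=\eps|\mathcal F|^2+o(1)\,|\mu|\,|\mathcal F| .
\]
Hence $\mu=0$ and $\mathcal R=0$. The enclosed set $E_\eps$ solves \eqref{EL} and has the properties stated in (ii).

\subsection*{Uniqueness}

Let $E_k$ be as in (iii). The proof of (i) produces tensions satisfying \eqref{BAL}, and by nondegeneracy they are the given $t_{ij}>0$. So alternative (b) holds at every contact, and the ratio between the radius of the neck of $E_k$ and that of $M$ tends to $1$. Let $\beta_{ij}\to0$ be the vector from the center of the neck of $M$ to the point $p_k$ of Theorem~\ref{NECK}.

We claim that $\partial E_k=\{x+X(x):x\in M\}$ for a function $u$ with $\|u\|\to0$. For fixed $\Lambda$, on $\{\rho\le2\Lambda a\}$ and on $\{\rho\ge1/(2\Lambda)\}$ this follows from the convergence to the catenoids and to the spheres. In between, the corresponding sheets of $\partial E_k-\beta_{ij}$ and of $M$ are graphs satisfying \eqref{DEC}, so their second derivatives are at most $C\theta^2/\rho$. Integrating outward from $\rho=\Lambda a$, we see that one sheet is a normal graph $u$ over the other, with
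\[
\frac{|u|}\rho+|\nabla u|\le\frac C\Lambda+o(1),\qquad
\frac\rho\theta\big(|\nabla^2u|+\rho^\sigma[\nabla^2u]_\sigma\big)\le C\theta\le\frac C{\sqrt\Lambda}.
\]
Since $\Lambda$ is arbitrary, the claim follows.

Finally, we arrange the normalizations. The vector $(1-\Pi)\mathcal Z$ does not depend on $\beta$. As a function of a small rigid motion applied to $E_k$, it converges in $C^1$ to a submersion onto $\mathcal K$ that vanishes at the identity. So it vanishes for some rigid motion tending to the identity. Next we replace $\beta_{ij}$ by $\beta_{ij}+a\beta'$. As a function of $\beta'$, the vector $\mathcal Y_{ij}$ converges in $C^1$ to a map that vanishes at $0$. Its derivative there is a negative multiple of the integral of $\nu\otimes\nu$ over a piece of the catenoid, which is invertible. So $\mathcal Y_{ij}=0$ for some $\beta'\to0$. The proof of the claim is not affected by these changes.

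Take $\mu:=0$, and let $m+\lambda$ be the constant in \eqref{EL}, so that $\lambda\to0$. Then $\Psi(v)=0$ and $\|v\|\to0$. For large $k$, $v$ is the unique solution with $\|v\|\le r_1$. Hence $E_k$ is congruent to $E_{\eps_k}$, which proves (iii).

\section{Proof of Corollary~\ref{FOUR}}\label{secfour}

By Theorem~\ref{MAIN}, it is enough to show that there are exactly four balanced clusters with $N\le3$, up to congruence, and that they are nondegenerate. For $r\ge2$ let
\[
\psi(r):=-2\,\frac d{dr}\iint_{B_1\times B_1(re_n)}\frac{dx\,dy}{|x-y|^\alpha}>0 .
\]
If we set $t_{ij}:=0$ for the pairs that are not in contact, \eqref{BAL} reads
\begin{equation}\label{PAIR}
\sum_{j\ne i}\big(\psi(|c_i-c_j|)-t_{ij}\big)\,e_{ij}=0\qquad\mbox{for every }i.
\end{equation}

For $N=1$ the cluster is trivially nondegenerate, and the corresponding critical point is the ball.

For $N=2$, and for three points not on a line, the vectors $e_{ij}$ with $i$ fixed are linearly independent. So $t_{ij}=\psi(|c_i-c_j|)>0$ for all pairs, and all pairs are in contact. This gives two tangent balls and the equilateral triangle. If $(z,\dot t)$ is in the kernel of $D^2\mathcal L$, then $z$ preserves all distances to first order, and so $z\in\mathcal K$. It follows that $\sum_j\dot t_{ij}e_{ij}=0$ for every $i$, and hence $\dot t=0$.

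For three points on a line, with $c_2$ in the middle, \eqref{PAIR} at $i=1$ and $i=3$ forces $\{1,2\}$ and $\{2,3\}$ to be contacts. This cluster is balanced, with $t_{12}=t_{23}=\psi(2)+\psi(4)$. Let $(z,\dot t)$ be in the kernel. After subtracting an element of $\mathcal K$, we have $z_1=z_3=0$, and $z_2$ is orthogonal to the line. The transversal part of the linearization of \eqref{PAIR} at $i=1$ is $-\psi(4)z_2/2=0$. So $z=0$, and then $\dot t=0$.

The four clusters are not congruent to each other. Hence, for small volume, they give four distinct critical points, with $Q$ close to $1$, $2$, $3$ and $3$. By parts (i) and (iii) of Theorem~\ref{MAIN}, there are no others with $Q\le Q_o$.

\end{document}
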